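\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{notation}{Notation}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cores}{cor}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}

\begin{document}

\title[Large class groups in every signature]{Class groups and even $K$-groups of large rank\\ in every signature}
\author{Claude}
\date{Autonomous unpublished manuscript}

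\begin{abstract}
Fix an integer $m>1$. In every large degree $d$ and every signature we construct infinitely many number fields whose class group has $m$-rank at least $\frac{m}{(m-1)\varphi(m)}d-O(1)$. For totally real fields this replaces Nakano's lower bound $1$ by a bound that is linear in $d$. For $m=2$ we obtain rank $2d-2$, where Levin obtained about $3d/2$ without prescribing the signature. In the same fields all of the groups $K_{2i}(\cO_F)$ have $m$-rank linear in $d$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For a finite abelian group $A$, let $\rk_mA$ be the largest integer $n$ for which $(\ZZ/m)^n$ embeds in $A$. A well-known conjecture predicts that, for all $m,d>1$, the number $\rk_m\Cl(F)$ is unbounded as $F$ runs over the number fields of degree $d$. Genus theory proves this when $m$ divides $d$. In general, a long-standing problem is to find ranks that are attained by infinitely many fields and are as large as possible. Its history is surveyed by Gillibert and Levin in \cite{GL}.

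The classical constructions exhibit elements of $F$ that generate $m$-th powers of ideals, and then discard as many of them as the rank of the unit group. This loss is greatest for totally real fields. In this article we give a construction that avoids it.

\subsection{Fields of prescribed signature}

Extending work of Yamamoto \cite{Y} and of Azuhata and Ichimura \cite{AI}, Nakano \cite{N} proved that for every $m$ and every signature $(r_1,r_2)$ of degree $d>1$ there are infinitely many fields with
\[ \rk_m\Cl(F)\ge r_2+1. \]
For totally real fields this gives rank one, however large the degree. For $m=2$ and odd $d$, Ichimura \cite{I} found totally real fields with rank $d-1$. Gillibert and Gillibert \cite{GG} improved on Nakano's bound for Galois fields whose group embeds in $\mathrm{PGL}_2(\QQ)$. If the signature is left free and $d$ is larger than about $m^2$, then Levin \cite{L} (see also \cite{GL}) obtained
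\begin{equation}\label{levin}
\rk_m\Cl(F)\ge\Big\lceil\Big\lfloor\frac{d+1}2\Big\rfloor+\frac d{m-1}-m\Big\rceil .
\end{equation}

Throughout the article we fix integers $m\ge2$ and $d\ge\max(3,m-1)$, and we put
\[ s:=\Big\lfloor\frac d{m-1}\Big\rfloor,\qquad j:=d-(m-1)s,\qquad r:=d+s=ms+j. \]
An \emph{$S_d$-field} is a number field of degree $d$ whose normal closure has Galois group $S_d$.

\begin{theorem}\label{main}
Suppose that $N:=\lfloor (r-1)/\varphi(m)\rfloor-1$ is positive. For every $(r_1,r_2)$ with $r_1+2r_2=d$, there are infinitely many $S_d$-fields $F$ of signature $(r_1,r_2)$ such that
\[ \rk_m\Cl(F)\ge N\qquad\text{and}\qquad \rk_mK_{2i}(\cO_F)\ge N-1\ \text{ for all } i\ge1. \]
In particular, for $m=2$ one has $\rk_2\Cl(F)\ge 2d-2$.
\end{theorem}

For $m=2$ this exceeds (\ref{levin}) in every degree $d\ge3$, and it raises the coefficient of $d$ from $3/2$ to $2$. For $m=3$ it gives totally real fields with $3$-rank about $3d/4$. The assertion about $K$-groups shows that, in every large degree and every signature, a single field can have an element of order $m$ in all of its even $K$-groups.

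\begin{corollary}\label{tower}
Let $p$ be a prime and let $d\ge4p^2$. In every signature there are infinitely many $S_d$-fields whose $p$-class field tower is infinite.
\end{corollary}

If the signature is left free, the same polynomials give the following bound. It is larger than (\ref{levin}) for every $m\ge4$, and it does not require $d$ to be of the size of $m^2$.

\begin{theorem}\label{free}
There are infinitely many $S_d$-fields $F$ such that
\[ \rk_m\Cl(F)\ge\Big\lfloor\frac{d-1}2\Big\rfloor+\Big\lfloor\frac d{m-1}\Big\rfloor-1 . \]
\end{theorem}

\subsection{Unramified cohomology classes}

We deduce Theorem \ref{main} from a result about arbitrary finite Galois modules.

\begin{theorem}\label{modules}
Let $E/\QQ$ be a Galois extension of degree $e$ that contains $\mu_m$, and let $S_0$ be a finite set of primes. Suppose that $N:=\lfloor(r-1)/e\rfloor-1$ is positive. In every signature there are infinitely many $S_d$-fields $F$ with the following property.

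For each finite $(\ZZ/m)[\Gal(E/\QQ)]$-module $M$, the group $H^1(F,M)$ has a subgroup isomorphic to $M^N$ whose elements are unramified at all finite places, and are trivial at all archimedean places and all places above $S_0$.
\end{theorem}

The fields are residue fields of fibres of a function of degree $d$ on the curve $y^m=P(x)/x^j$. The use of functions of small degree on superelliptic curves in this problem is due to Levin \cite{L}, and the device of subtracting an approximate root of $P$ goes back to Mestre \cite{M2}. The idea of specializing \'etale covers to unramified extensions, so that the units play no role, appears in work of Mestre \cite{M1} and of Bilu and Gillibert \cite{BG}.

We combine these ideas by placing the roots of $P$ in $E$ and corestricting Kummer classes from $EF$ to $F$. A degeneration over $\RR$ then allows us to choose the signature and to control the real places without giving up any classes. The factor $x^j$ allows every degree $d$ to be treated in the same way.

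\subsection{What remains open}

We do not prove the unboundedness conjecture for any new pair $(m,d)$. Also, the bound in Theorem \ref{main} depends on $m$. It improves on Nakano's bound exactly when $N>r_2+1$, and so it gives nothing new if $d$ is fixed and $m$ is large. For cubic fields, $2$-ranks larger than ours are known (see \cite{GL}).

\begin{notation}
For an abelian group $A$ we write $A/m$ for the cokernel of multiplication by $m$. For finite $A$, the number $\rk_mA$ is the minimum of $\rk_{p^a}A$ over the prime powers $p^a$ that exactly divide $m$. It is unchanged by duality and does not increase on passing to a subgroup or a quotient. By the theory of elementary divisors, the quotient of $(\ZZ/m)^n$ by a subgroup with $k$ generators has $m$-rank at least $n-k$.
\end{notation}

\section{A pencil of polynomials}

In this section we construct the family of fields, together with elements whose divisors are divisible by $m$.

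\subsection{Definition and monodromy}

Let $P$ be a monic polynomial of degree $r$ over a field of characteristic zero. There is a unique monic polynomial $h$ of degree $s$ such that
\[ h(0)=0\qquad\text{and}\qquad \deg(x^jh^m-P)\le d. \]
Indeed, a comparison of the coefficients of $x^{r-1},\dots,x^{r-s+1}$ determines the coefficients of $h$ one after another, as polynomials in those of $P$. We define
\[ f_t(x):=x^j(h(x)+t)^m-P(x). \]
This has degree at most $d$ in $x$, and its coefficient of $x^d$ is the sum of $mt$ and a constant.

Identify the monic polynomials of degrees $r$ and $s$ with $\Aff^r$ and $\Aff^s$, and the polynomials of degree at most $d$ with $\Aff^{d+1}$. Then
\begin{equation}\label{iso}
\Aff^r\times\Aff^1\longrightarrow\Aff^s\times\Aff^{d+1},\qquad (P,t)\longmapsto(h+t,\,f_t)
\end{equation}
is an isomorphism. Its inverse sends $(H,f)$ to $(x^jH^m-f,\,H(0))$.

\begin{definition}
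A monic polynomial $P\in\CC[x]$ of degree $r$ is \emph{admissible} if it is separable, $P(0)\neq0$, and for every $t\in\CC$ the binary form of degree $d$ attached to $f_t$ is non-zero and has at least $d-1$ distinct zeros in $\PP^1(\CC)$.
\end{definition}

\begin{lemma}\label{generic}
The admissible polynomials contain a non-empty Zariski open subset of $\Aff^r$.
\end{lemma}

\begin{proof}
The binary forms of degree $d$ that vanish identically or have at most $d-2$ distinct zeros make up a closed subset of $\Aff^{d+1}$ of dimension $d-1$. By (\ref{iso}), the pairs $(P,t)$ for which $f_t$ lies in this subset make up a variety of dimension $s+d-1=r-1$. Its projection to $\Aff^r$ is not dense. The other two conditions are open and non-empty.
\end{proof}

For the rest of this section we fix an admissible $P\in\QQ[x]$. Since $P$ has a simple non-zero root, the equation
\begin{equation}\label{curve}
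x^jy^m=P(x)
\end{equation}
defines a geometrically irreducible curve. Let $W$ be its smooth projective model, and regard $t:=y-h(x)$ as a function on $W$.

\begin{lemma}\label{monodromy}
The map $t:W\to\PP^1$ has degree $d$ and geometric monodromy group $S_d$.
\end{lemma}

\begin{proof}
We have $\CC(W)=\CC(x,t)$ and $f_t(x)=0$. As a polynomial in $t$ over $\CC(x)$, $f_t(x)$ is irreducible of degree $m$. Its leading coefficient $x^j$ and its constant term $x^jh^m-P$ are coprime. It is therefore irreducible in $\CC[x,t]$, and so the degree of the map is $\deg_xf_t=d$.

Each zero of the binary form attached to $f_{t_0}$, for $t_0\in\CC$, lifts to a point of $W$ above $t_0$. Hence this fibre has at least $d-1$ points, and the local monodromy at $t_0$ is trivial or a transposition. The monodromy group is transitive and is generated by loops around the finite branch points. A transitive group generated by transpositions is the full symmetric group.
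\end{proof}

\subsection{Specialization}\label{spec}

Let $E$ be a number field, and let $R$ be a non-empty set of roots of $P$ such that
\begin{itemize}
\item[(R1)] $R\subset E$, and at least one root of $P$ is not in $R$;
\item[(R2)] if $j>0$, then every element of $R$ is an $m$-th power in $E$.
\end{itemize}
Let $D$ be the group of functions $\delta:R\to\ZZ$ whose values sum to zero. For $\delta\in D$ we put
\[ u_\delta(x):=\prod_{\beta\in R}(x-\beta)^{\delta(\beta)}\in E(x)^\times. \]

\begin{lemma}\label{indep}
The map $\delta\mapsto u_\delta$ induces an injection $D/m\to\CC(W)^\times/m$.
\end{lemma}

\begin{proof}
By Kummer theory, the kernel of $\CC(x)^\times/m\to\CC(W)^\times/m$ is generated by $P/x^j$. Suppose that $u_\delta=(P/x^j)^k$ in $\CC(x)^\times/m$. Taking orders at a root of $P$ outside $R$ shows that $m$ divides $k$. Taking orders at $\beta\in R$ then shows that $m$ divides $\delta(\beta)$.
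\end{proof}

\begin{proposition}\label{special}
Let $I\subset\RR$ be a non-empty open interval, $S$ a finite set of primes, and $E'$ a number field containing $E(\mu_m)$. There exists $t\in I\cap\QQ$ for which $f_t$ has degree $d$ and Galois group $S_d$ over $E'$, and for which the following hold. Here $\theta$ is a root of $f_t$, $F:=\QQ(\theta)$ and $L:=EF$.
\begin{itemize}
\item[(i)] The map $\delta\mapsto u_\delta(\theta)$ induces an injection $D/m\to(E'F)^\times/m$.
\item[(ii)] Each $u_\delta(\theta)$ is an $m$-th power in $L_w$ for every place $w$ above $S$.
\item[(iii)] Each $u_\delta(\theta)$ has valuation divisible by $m$ at every finite place of $L$.
\end{itemize}
As $t$ varies, infinitely many non-isomorphic fields $F$ arise in this way.
\end{proposition}

\begin{proof}
Enlarge $S$ so that $P$ has $S$-integral coefficients and so that $P(0)$ and the discriminant of $P$ are $S$-units.

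We first show that (ii) holds as soon as $|t|_\ell$ is large enough for each $\ell\in S$. Fix an embedding of $E$ in $\overline\QQ_\ell$, and let $\theta\in\overline\QQ_\ell$ be any root of $f_t$. Then $y:=h(\theta)+t$ satisfies $\theta^jy^m=P(\theta)$. If $|\theta|_\ell$ is bounded above, and is also bounded away from zero in the case $j>0$, then $|y|_\ell$ and $|t|_\ell$ are bounded. So, when $|t|_\ell$ is large, every root $\theta$ is close to $\infty$, or else $j>0$ and $\theta$ is close to $0$.

Now $u_\delta(\infty)=1$, and if $j>0$ then $u_\delta(0)\in E^{\times m}$ by (R2) and the condition $\sum\delta(\beta)=0$. The binomial series shows that there is an $\varepsilon>0$ such that, in any finite extension of $\QQ_\ell$, each $z$ with $|z-1|_\ell<\varepsilon$ is an $m$-th power. Applying this to a basis of $D$ and to each of the finitely many embeddings of $E$, we obtain the claim.

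Next, Lemmas \ref{monodromy} and \ref{indep} show that adjoining the $m$-th roots of all the $u_\delta$ to $E'(W)$ gives a geometrically irreducible cover of the $t$-line of degree $d\cdot\#(D/m)$. We apply Hilbert's irreducibility theorem to this cover and to the Galois closure of $W\to\PP^1$. It shows that, for $t$ outside a thin subset of $E'$, the polynomial $f_t$ has degree $d$ and Galois group $S_d$ over $E'$, and (i) holds.

A thin subset of $E'$ meets $\QQ$ in a thin subset of $\QQ$, and the complement of a thin subset of $\QQ$ is dense in $\RR\times\prod_{\ell\in S}\QQ_\ell$ (see \cite[\S3.2 and Theorem 3.5.3]{S}). We can therefore choose $t\in I\cap\QQ$ so that both (i) and (ii) hold.

We now prove (iii). At places above $S$ it follows from (ii). Let $w$ be the normalized valuation of $L$ at any other finite place. All elements of $R$ are $w$-units. If $w(\theta)<0$, then $w(\theta-\beta)=w(\theta)$ for all $\beta\in R$, and so $w(u_\delta(\theta))=0$. If $w(\theta)\ge0$, it suffices to consider a $\beta\in R$ with $w(\theta-\beta)>0$. In that case $\theta$ is congruent to the unit $\beta$, and $P(\theta)/(\theta-\beta)$ is congruent to the unit $P'(\beta)$. Hence
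\[ w(\theta-\beta)=w\big(P(\theta)/\theta^j\big)=m\cdot w(h(\theta)+t), \]
which proves (iii).

Finally, we may enlarge $E'$ so that it contains the normal closures of any finite list of fields already constructed. The resulting field $F$ is then isomorphic to none of them.
\end{proof}

\section{Control of the real places}

We now choose $P$ so that some members of the pencil have a given signature $(r_1,r_2)$.

\subsection{A degeneration over $\RR$}

\begin{lemma}\label{real}
There exist a monic separable $P^0\in\RR[x]$ of degree $r$ with $P^0(0)\ne0$, and a real number $t_0$, such that the associated polynomial $f_{t_0}$ is separable of degree $d$ and has exactly $r_1$ real roots. One can also arrange that
\begin{itemize}
\item[(a)] $P^0$ has at most two real roots.
\end{itemize}
If $m=2$, then one can instead arrange that
\begin{itemize}
\item[(b)] all roots of $P^0$ are real and are smaller than every real root of $f_{t_0}$.
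\end{itemize}
\end{lemma}

\begin{proof}
Choose a separable $f\in\RR[x]$ of degree $d$ with exactly $r_1$ real roots, all greater than $1$. Choose a monic separable $H\in\RR[x]$ of degree $s$ that is coprime to $xf$ and whose real roots lie in $(0,1)$. In case (a) we take $H$ to have at most one real root, and in case (b) we take all of its roots to be real. For a small real $c\neq0$ we put
\[ P^0:=x^jH^m-cf,\qquad t_0:=H(0). \]
Then $f_{t_0}=cf$ by (\ref{iso}), and $P^0(0)\ne0$.

Let $\rho$ be a root of $x^jH^m$, of multiplicity $n\in\{m,j\}$. Near $\rho$, the equation $P^0=0$ reads
\[ (x-\rho)^ng_\rho(x)=c,\qquad\text{where}\quad g_\rho:=\frac{x^jH^m}{(x-\rho)^nf} \]
is analytic and non-zero at $\rho$. For small $c\ne0$ this equation has $n$ simple roots near $\rho$. These account for all the roots of $P^0$, which is therefore separable.

If $\rho$ is not real, none of the nearby roots is real. If $\rho$ is real and $n$ is odd, exactly one of them is real. If $\rho$ is real and $n$ is even, two of them are real when $c\,g_\rho(\rho)>0$, and none is real otherwise.

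In case (a) there are at most two real $\rho$. If there are two and both have even multiplicity, then $m$ and $j$ are even, so both numbers $g_\rho(\rho)$ have the sign that $f$ takes on $[0,1]$. We can thus always choose the sign of $c$ so that no $\rho$ of even multiplicity gives a real root. This proves (a).

In case (b) we have $m=2$ and $j=0$. If $cf$ is positive on $[0,1]$, then all $2s=r$ roots of $P^0$ lie in $(0,1)$.
\end{proof}

\subsection{Approximation}

Let $E$, $e$ and $N$ be as in Theorem \ref{modules}, and put $G:=\Gal(E/\QQ)$. The field $E$ is totally complex or totally real, and in the second case $m=2$ and $j=0$.

\begin{proposition}\label{choice}
There exist $\beta_0,\dots,\beta_N\in E$, a monic $g\in\QQ[x]$ of positive degree, and a non-empty open interval $I\subset\RR$ with the following properties.
\begin{itemize}
\item[(i)] The polynomial $P:=g\cdot\prod_{i=0}^N\prod_{\sigma\in G}(x-\sigma\beta_i)$ has degree $r$ and is admissible.
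\item[(ii)] If $j>0$, then each $\beta_i$ is an $m$-th power in $E$.
\item[(iii)] For $t\in I$, the polynomial $f_t$ is separable of degree $d$ and has exactly $r_1$ real roots. If $E$ is totally real, these roots are greater than all the $\sigma\beta_i$.
\end{itemize}
\end{proposition}

\begin{proof}
Take $(P^0,t_0)$ as in case (a) of Lemma \ref{real} if $E$ is totally complex, and as in case (b) otherwise. By definition $(N+1)e\le r-1$. In case (a) the integer $(N+1)e$ is even, while the number of non-real roots of $P^0$ is even and at least $r-2$. So there are at least $(N+1)e$ non-real roots.

In both cases we can therefore write $P^0$ as the product of a monic real polynomial $g^0$ of positive degree and the characteristic polynomials over $\RR$ of elements $b_0,\dots,b_N$ of $(E\otimes\RR)^\times$. Since $P^0$ is separable, the map that sends $(b_0,\dots,b_N,g^0)$ to this product is a local homeomorphism onto an open subset of $\Aff^r(\RR)$. By Lemma \ref{generic}, the product is admissible on a dense open subset of a small neighbourhood of $(b_0,\dots,b_N,g^0)$.

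The field $E$ is dense in $E\otimes\RR$. If $j>0$, then $E\otimes\RR$ is a product of copies of $\CC$, and so $E^{\times m}$ is also dense. We can thus find $(\beta_0,\dots,\beta_N,g)$ satisfying (i) and (ii), with $P$ as close to $P^0$ as we wish. The conditions in (iii) are open conditions on $(P,t)$ that hold at $(P^0,t_0)$, so they hold on a small interval $I$ around $t_0$.
\end{proof}

\section{The proofs of the main results}

\subsection{The proof of Theorem \ref{modules}}

Take $P$ and $I$ as in Proposition \ref{choice}. The set $R:=\{\sigma\beta_i: 0\le i\le N,\ \sigma\in G\}$ has $(N+1)e$ elements and satisfies (R1) and (R2). Let $S$ consist of $S_0$, the primes dividing $m$ and the primes that ramify in $E$.

Proposition \ref{special}, applied with $E'=E$, gives infinitely many $S_d$-fields $F=\QQ(\theta)$ of signature $(r_1,r_2)$. Fix one of them and put $L:=EF$. Since $f_t$ is irreducible over $E$, restriction identifies $\Gal(L/F)$ with $G$. For $1\le i\le N$ we set
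\[ u_i:=\frac{\theta-\beta_i}{\theta-\beta_0}\in L^\times,\qquad\text{so that}\qquad \sigma u_i=\frac{\theta-\sigma\beta_i}{\theta-\sigma\beta_0}\quad(\sigma\in G). \]
By Proposition \ref{special}(i), the $Ne$ elements $\sigma u_i$ are a basis of a free $\ZZ/m$-submodule of $L^\times/m$. This submodule is a direct summand, because $\ZZ/m$ is self-injective.

Let $M$ be a finite $(\ZZ/m)[G]$-module and put $M':=\Hom(\mu_m,M)$, which is isomorphic to $M$ as an abelian group. The absolute Galois group of $L$ acts trivially on $\mu_m$ and $M$. Kummer theory therefore gives a $G$-equivariant identification
\[ H^1(L,M)=(L^\times/m)\otimes M'. \]
We define a homomorphism
\[ \kappa:(M')^N\to H^1(F,M),\qquad (a_i)_i\mapsto\cores_{L/F}\Big(\sum_{i=1}^Nu_i\otimes a_i\Big). \]
The restriction of $\kappa((a_i)_i)$ to $L$ is $\sum_{i,\sigma}\sigma u_i\otimes\sigma a_i$, and this vanishes only if every $a_i$ is zero. Hence $\kappa$ is injective.

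It remains to check the local conditions. The localization of a corestriction at a place $v$ of $F$ is the sum of the local corestrictions from the places $w$ of $L$ above $v$.

If $v$ lies above $S$, then each $u_i$ is an $m$-th power in $L_w$ by Proposition \ref{special}(ii). The same is true if $v$ is archimedean: either $w$ is complex, or $E$ is totally real and $u_i$ is positive at $w$ by Proposition \ref{choice}(iii). In both cases the image of $\kappa$ is trivial at $v$.

For any other $v$, the extension $L_w/F_v$ is unramified and $w\nmid m$. By Proposition \ref{special}(iii), $u_i$ is the product of a unit and an $m$-th power in $L_w$. Thus $u_i\otimes a_i$ is unramified at $w$, and its corestriction is unramified at $v$. This proves the theorem. \qed

\subsection{The proof of Theorem \ref{main}}

We apply Theorem \ref{modules} with $E=\QQ(\mu_m)$ and with $S_0$ the set of primes dividing $m$. Let $F$ be any of the resulting fields.

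Taking $M=\ZZ/m$, we obtain a group of characters isomorphic to $(\ZZ/m)^N$, all unramified at every finite place and trivial at every archimedean place. By class field theory these are characters of $\Cl(F)$. Hence $\rk_m\Cl(F)\ge N$.

Now fix $i\ge1$ and a prime power $p^a$ that exactly divides $m$. For a $p$-primary Galois module $T$ that is unramified outside $p$ and $\infty$, we write $Z^n(T)$ for the kernel of
\[ H^n(\cO_F[1/p],T)\to\bigoplus_{v\mid p\infty}H^n(F_v,T). \]
We use two known facts.
\begin{itemize}
\item Poitou--Tate duality identifies $Z^2(\ZZ_p(i+1))$ with the Pontryagin dual of $Z^1(\QQ_p/\ZZ_p(-i))$. This follows from \cite[(8.6.7)]{NSW} by passage to the limit.
\item The image of the \'etale Chern character
\[ K_{2i}(\cO_F)\otimes\ZZ_p\to H^2(\cO_F[1/p],\ZZ_p(i+1)) \]
contains $Z^2(\ZZ_p(i+1))$. For odd $p$ the map is surjective \cite{DF}. For $p=2$ its image contains every class that vanishes at the real places \cite[Theorems 0.4 and 0.6]{RW}.
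\end{itemize}

Taking $M=\mu_{p^a}^{\otimes(-i)}$, we obtain a subgroup of $Z^1(M)$ isomorphic to $(\ZZ/p^a)^N$. The kernel of $Z^1(M)\to Z^1(\QQ_p/\ZZ_p(-i))$ is a subquotient of the finite cyclic group $H^0(F,\QQ_p/\ZZ_p(-i))$, and so is cyclic. The image therefore has $p^a$-rank at least $N-1$.

By the two facts above, the finite group $K_{2i}(\cO_F)$ has a subquotient of $p^a$-rank at least $N-1$. As this holds for every $p$ dividing $m$, the theorem follows. \qed

\subsection{The proof of Corollary \ref{tower}}

By the theorem of Golod and Shafarevich \cite{R}, the $p$-class field tower of $F$ is infinite whenever
\[ \rk_p\Cl(F)\ge2+2\sqrt{\rk_p(\cO_F^\times/p)+1}. \]
We apply Theorem \ref{main} with $m=p$. For $p=2$ it suffices to note that $2d-2\ge2+2\sqrt{d+1}$ for $d\ge16$.

Let $p$ be odd. An $S_d$-field with $d\ge3$ contains no roots of unity other than $\pm1$, so $\rk_p(\cO_F^\times/p)\le d-1$. Since $d\ge4p^2$ we have $s\ge4(p-1)$, and hence
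\[ N\ge\frac{d+s}{p-1}-2\ge\frac d{p-1}+2\ge2\sqrt d+2, \]
as required. \qed

\subsection{The proof of Theorem \ref{free}}

Here we use \S\ref{spec} with $E=\QQ$. Let $P$ be a product of $r$ rational linear factors such that $r-1$ of the roots are positive $m$-th powers, and such that the sign of the last root makes $P(0)$ negative. These polynomials are Zariski dense in $\Aff^r$, so by Lemma \ref{generic} we can take $P$ to be admissible. Let $R$ be the set of the first $r-1$ roots.

We claim that $t$ has at most two real poles on $W$. All of its poles lie above $x=\infty$ or, if $j>0$, above $x=0$.

There are $m$ points above $x=\infty$, distinguished by the value $\zeta\in\mu_m$ of $y/x^s$. Only those with $\zeta=\pm1$ are real. The identity
\[ t=\frac{P-x^jh^m}{x^j(y^{m-1}+y^{m-2}h+\dots+h^{m-1})} \]
shows that $t$ is regular at the point with $\zeta=1$, since there the denominator has a pole of order exactly $d$.

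If $j>0$, put $k:=\gcd(m,j)$. There are $k$ points above $x=0$, distinguished by the value of $x^{j/k}y^{m/k}$. By (\ref{curve}) this value is a $k$-th root of the negative number $P(0)$, so at most one of these points is real. This proves the claim.

For large real $T$, all points of the fibres above $T$ and $-T$ are close to poles of $t$. Near each real pole the two fibres together have exactly two real points, and near the other poles they have none. There is therefore an open interval $I$ over which every fibre has at most two real points.

We apply Proposition \ref{special} with this interval and with $E'=\QQ(\mu_{2m})$. It gives infinitely many $S_d$-fields $F$ with $r_1\le2$, and hence with $r_2\ge\lfloor(d-1)/2\rfloor$. Since $-1$ is an $m$-th power in $E'$, claim (i) of that proposition shows that $D/m\simeq(\ZZ/m)^{r-2}$ injects into $F^\times/\pm F^{\times m}$.

By claim (iii), we can write $u_\delta(\theta)\cO_F=\mathfrak a_\delta^m$ for a fractional ideal $\mathfrak a_\delta$. The assignment $\delta\mapsto[\mathfrak a_\delta]$ is a homomorphism $D/m\to\Cl(F)$. Its kernel embeds in $(\cO_F^\times/\{\pm1\})/m$, and so can be generated by $r_1+r_2-1$ elements. It follows that
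\[ \rk_m\Cl(F)\ge(r-2)-(r_1+r_2-1)=r_2+s-1\ge\Big\lfloor\frac{d-1}2\Big\rfloor+\Big\lfloor\frac d{m-1}\Big\rfloor-1. \]
This completes the proof. \qed

\end{document}
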